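# Log canonical modifications, Bernstein–Sato roots, and Igusa zeta functions of arrangements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every hypersurface in every dimension, each boundary divisor of the log canonical modification yields a root of the Bernstein–Sato polynomial. No non-resonance or genericity hypothesis is needed, and the result extends to ideals. We deduce the strong monodromy conjecture for all hypersurfaces whose log canonical modification is an embedded $\mathbb Q$-resolution. We also deduce it for all products of linear ideals, that is, for the univariate specializations of the analytic zeta functions of Maglione and Voll. For hyperplane arrangements we prove a converse: for almost all primes, every dense edge gives an actual pole.

## 1. Introduction

Let $X$ be a smooth irreducible affine complex variety of dimension $n$, and let $\mathfrak a$ be a proper ideal generated by nonzero functions $g_1,\dots,g_r$ on $X$. A prime divisor $E$ on a birational model $Y\to X$ has *numerical data*
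$$N_E=\min_j \operatorname{ord}_E g_j,\qquad \nu_E=1+\operatorname{ord}_E K_{Y/X}.$$
If $N_E>0$, we call $-\nu_E/N_E$ its *candidate pole*. In this paper we give a geometric condition on $E$ which forces this number to be a root of the Bernstein–Sato polynomial $b_{\mathfrak a}$.

Recall from [BMS] that $b_{\mathfrak a}$ is the monic polynomial $b$ of least degree such that
$$b(s_1+\dots+s_r)\,g^{\mathbf s}\in\sum_{c\in\mathbb Z^r,\ \sum c_j=1}\mathcal D_X[\mathbf s]\prod_{c_j<0}\binom{s_j}{-c_j}\,g^{\mathbf s+c},\tag{1.1}$$
where $g^{\mathbf s}=\prod_j g_j^{s_j}$. It is independent of the generators. For $\mathfrak a=(f)$ it is the usual polynomial $b_f$.

Suppose that the $g_j$ are polynomials over a number field $K$. For a $p$-adic field $F\supseteq K$ and a Schwartz–Bruhat function $\Phi$, the *Igusa zeta function* is
$$\mathsf Z_{\mathfrak a,\Phi}(s)=\int_{F^n}\Phi\cdot\max_j|g_j|^s\,|\mathrm d\mathbf X|.$$
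The real parts of its poles are candidate poles of divisors on any log resolution over $K$; cf. [VZ]. The *strong monodromy conjecture* of Igusa and Denef–Loeser predicts that they are roots of $b_{\mathfrak a}$. Its motivic form asks that the motivic zeta function can be written with denominators $1-\mathbb L^{-\nu}T^{N}$ satisfying $b_{\mathfrak a}(-\nu/N)=0$. This form implies the one for topological zeta functions.

Most candidate poles are neither poles nor roots. We select divisors by means of the following model, which exists and is unique by a theorem of Odaka and Xu [OX].

**Definition 1.1.** Let $g$ be a nonzero function on $X$. Its *log canonical modification* is the projective birational morphism $\pi:X'\to X$ with the following properties. The variety $X'$ is normal, and $\pi$ is an isomorphism outside $V(g)$. For the reduced divisor $D'=\pi^{-1}V(g)$, the pair $(X',D')$ is log canonical and $K_{X'}+D'$ is $\pi$-ample.

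We call $E$ *balanced* if $g_1,\dots,g_r$ vanish to the same positive order along $E$. Our main result is the following.

**Theorem A.** *Let $(X',D')$ be the log canonical modification of $g_1\cdots g_r$. If $E$ is a balanced component of $D'$, then $b_{\mathfrak a}(-\nu_E/N_E)=0$.*

*In particular, for every nonconstant function $f$, every boundary component $E$ of the log canonical modification of $f$ satisfies $b_f(-\nu_E/N_E)=0$.*

**Remark 1.2.** Theorem A does not settle the strong monodromy conjecture in general. Divisors over singular points of $(X',D')$ may contribute further poles; see Section 5.4.

### 1.1. The strong monodromy conjecture

The pair $(X',D')$ is an *embedded $\mathbb Q$-resolution* if it is, locally analytically, the quotient of a union of coordinate hyperplanes in $\mathbb C^n$ by a finite diagonal group.

**Theorem B.** *The motivic strong monodromy conjecture holds for*

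1. *every function whose log canonical modification is an embedded $\mathbb Q$-resolution, and*
2. *every ideal whose normalized blow-up is a log resolution.*

Part (2) rests on the first of the following two consequences of our method. Recall that the *Rees valuations* of $\mathfrak a$ are the prime divisors $E$ on its normalized blow-up with $N_E>0$.

**Corollary 1.3.** *The candidate pole of every Rees valuation of $\mathfrak a$ is a root of $b_{\mathfrak a}$.*

**Corollary 1.4.** *Let $g_1,\dots,g_r$ be forms of degree $d$ in $n$ variables. If $\mathbb P^{n-1}\setminus V(g_1\cdots g_r)$ is of log general type, then $b_{\mathfrak a}(-n/d)=0$.*

For plane curves, Theorem A amounts to Loeser's theorem on rupture divisors [Lo1]. Veys [Ve] showed that the log canonical model determines the poles in that case. In higher dimension, Loeser [Lo2] and Blanco–Budur–van der Veer [BBV] obtained roots under non-resonance hypotheses. For monomial ideals, Corollary 1.3 is known; cf. [HMY].

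For irreducible essential hyperplane arrangements, Corollary 1.4 is the $n/d$ conjecture of Budur–Mustaţă–Teitler [BMT]. After partial results such as [BSY, Wa], it was proved in 2026 by Davis–Yang [DY] and by Wu [Wu]. Other recent work treats certain ternary forms [BV] and poles of order $n-1$ [Es]. To our knowledge, Theorem A is not in the literature in any dimension $n\geq3$.

Several ideas in our proof are borrowed. We detect a root by a nonzero residue class in twisted cohomology, as Loeser does. We compare $\mathcal D_X[s]f^s$ with a direct image from a resolution, following Kashiwara [Ka]. Ampleness on a resolution is exploited in [BBV], and the vanishing theorem we use goes back to Esnault–Viehweg [EV].

The difficulty is that Kashiwara's direct image may have torsion, so that a functional equation on $X$ need not lift to it. We show that relative ampleness of the log canonical class removes this torsion, whatever resonances occur.

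### 1.2. Flag Hilbert–Poincaré series and their poles

Maglione and Voll [MV] associate with a hyperplane arrangement $\mathcal A$ the analytic zeta function
$$\zeta_{\mathcal A(\mathfrak o)}(\mathbf s)=\int_{\mathfrak o^n}\prod_{x}\|\mathcal A_x\|^{s_x}\,|\mathrm d\mathbf X|,$$
with one variable for each flat $x$ other than the ambient space. They prove that it is equivalent to their flag Hilbert–Poincaré series. Substituting $s_x=m_xs$, with $m_x\in\mathbb N_0$, gives the Igusa zeta function of the ideal $\prod_x I_x^{m_x}$, where $I_x$ is the ideal of $x$.

Let $\mathcal S$ be a finite set of proper affine subspaces of $K^n$, with multiplicities $m_x\geq1$. For a nonempty intersection $y$ of members of $\mathcal S$, let $y^\perp$ be its conormal space and put
$$N_y=\sum_{x\in\mathcal S,\ x\supseteq y}m_x.$$
We call $y$ *dense* if there is no nontrivial decomposition $y^\perp=W_1\oplus W_2$ such that each $x^\perp$, for $x\in\mathcal S$ containing $y$, lies in $W_1$ or in $W_2$.

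**Theorem C.** *Let $\mathfrak a=\prod_{x\in\mathcal S}I_x^{m_x}$. For every dense $y$, the number $-\operatorname{codim}(y)/N_y$ is a root of $b_{\mathfrak a}$. Consequently $\mathfrak a$ satisfies the strong monodromy conjecture, both in its motivic form and over every $p$-adic field containing $K$.*

If $\mathcal S$ consists of hyperplanes, this is the theorem of [DY, Wu]. In that case we also determine which candidate poles occur. We write $\mathfrak o$ for the valuation ring of $K_{\mathfrak p}$ and $q$ for the cardinality of its residue field.

**Theorem D.** *Let $f$ be a product of linear polynomials over $K$, and let $y$ be dense of codimension $k$. For almost all primes $\mathfrak p$ of $K$ there is a $\Phi$ such that $\mathsf Z_{f,\Phi}$ has a pole at every $s$ with*
$$q^{-s}=\xi\,q^{k/N_y},\qquad \xi\text{ a primitive }N_y\text{th root of unity}.$$
*If $y$ lies on all the hyperplanes, one may take for $\Phi$ the indicator function of $\mathfrak o^n$.*

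For almost all $\mathfrak p$, the real parts of the poles of $|f|^s$ are therefore exactly the numbers $-\operatorname{codim}(y)/N_y$ with $y$ dense. The residues at the real points are studied in [BSY]. They may vanish; see Section 5.3.

### 1.3. Notation

We abbreviate "simple normal crossings" to snc. For a $\mathbb Q$-divisor $A$, we write $\lceil A\rceil$ for its round-up. We use right $\mathcal D$-modules and refer to [HTT] for their basic theory. Sums over $c$ run over the index set in (1.1).

| Symbol | Description | Reference |
|---|---|---|
| $N_E$, $\nu_E$ | numerical data of $E$ | § 1 |
| $(X',D')$ | log canonical modification | Def. 1.1 |
| $\mathsf H^i(\mathcal L)$ | direct image of a logarithmic connection | Eq. (2.1) |
| $[\eta]$ | class of a top form in $\mathsf H^0(\mathcal L)$ | § 2 |
| $\mathcal L(*G)$ | sections of $\mathcal L$ with arbitrary poles along $G$ | § 2.1 |

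## 2. Direct images of logarithmic connections

In this section we assume that $X$ has étale coordinates $x_1,\dots,x_n$, with dual vector fields $\partial_k$. Let $W$ be a smooth irreducible variety of dimension $w$, let $B=\sum B_i$ be an snc divisor on $W$, and let $\psi:W\to X$ be projective. Let $\mathcal L$ be a line bundle with an integrable connection $\nabla$ having logarithmic poles along $B$.

Consider the complex of right $\psi^{-1}\mathcal D_X$-modules
$$\mathcal K^p(\mathcal L)=\Omega_W^p(\log B)\otimes\mathcal L\otimes_{\psi^{-1}\mathcal O_X}\psi^{-1}\mathcal D_X,$$
with differential
$$\eta\otimes P\longmapsto\nabla\eta\otimes P+\sum_k\psi^*\mathrm dx_k\wedge\eta\otimes\partial_kP.$$
We set
$$\mathsf H^i(\mathcal L)=\mathbb H^{w+i}(W,\mathcal K^\bullet(\mathcal L)).\tag{2.1}$$
A global section $\eta$ of $\Omega_W^w(\log B)\otimes\mathcal L$ defines a class $[\eta]=[\eta\otimes1]\in\mathsf H^0(\mathcal L)$. The same definitions apply if the connection has coefficients in a commutative $\mathbb C$-algebra $R$.

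### 2.1. Change of lattice

**Lemma 2.1.** *Let $G$ be a sum of components of $B$. Suppose that the residue $\rho_i\in R$ along each component $B_i$ of $G$ is such that $\rho_i-k$ is a unit for all $k\in\mathbb Z$. Then $\mathsf H^\bullet(\mathcal L)\to\mathsf H^\bullet(\mathcal L(*G))$ is an isomorphism.*

*Proof.* Cohomology commutes with direct limits, so it suffices to raise the pole order along one $B_i$ by one. The quotient complex is then $\mathcal K^\bullet(\mathcal L'|_{B_i})$, for a lattice $\mathcal L'$ with residue $\rho_i-k$.

Let $t$ be a local equation of $B_i$, and let $\iota$ be contraction with the canonical section $t\partial_t$ of $T_W(-\log B)|_{B_i}$. Regular one-forms pair to zero with this section, so $\iota$ anticommutes with $\psi^*\mathrm dx_k\wedge$. By Cartan's formula, $\iota\nabla+\nabla\iota=\rho_i-k$. The quotient is therefore acyclic. ∎

### 2.2. Vanishing

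**Definition 2.2.** We call $\mathcal L$ *negative* if $\mathcal L^{-1}-\sum\delta_iB_i$ is $\psi$-ample for some rational numbers $0\le\delta_i<1$.

We use the following logarithmic Akizuki–Nakano theorem; see [AMPW]. If $W$ is projective, $X$ is a point and $\mathcal L$ is negative, then
$$H^q(W,\Omega_W^p(\log B)\otimes\mathcal L)=0\quad\text{for }p+q<w.\tag{2.2}$$
Its relative form, for general $X$ and negative $\mathcal L$, reads
$$R^q\psi_*\bigl(\Omega_W^p(\log B)\otimes\mathcal L^{-1}(-B)\bigr)=0\quad\text{for }p+q>w.\tag{2.3}$$

To deduce (2.3), embed $W$ over $X$ by a multiple of the ample $\mathbb Q$-divisor. Take projective closures, resolve at infinity, and add the divisors at infinity to $B$. After subtracting a small exceptional divisor, the $\mathbb Q$-divisor extends to a relatively ample one whose fractional part lies in the new boundary. Now twist by a sufficiently ample divisor on the closure of $X$. Then (2.2), Serre duality and the Leray spectral sequence give (2.3).

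Neither statement involves the connection. This is why the next result holds for arbitrary residues.

**Proposition 2.3.** *Let $R=\mathbb C$, and let $\mathcal L$ be negative. Then*

1. *$\mathsf H^i(\mathcal L)=0$ for all $i<0$;*
2. *$[\eta]\neq0$ for every nonzero global section $\eta$ of $\Omega^w_W(\log B)\otimes\mathcal L$.*

*Proof.* (1) Consider the complex $\Omega_W^\bullet(\log B)\otimes\mathcal L\otimes_{\mathcal O_W}\mathcal D_W$. In local coordinates $t_i$ adapted to $B$, it is a Koszul complex on $w$ commuting operators of the form $t_i\partial_{t_i}+h_i$ or $\partial_{t_i}+h_i$, with regular functions $h_i$. Their symbols form a regular sequence. The complex is thus a locally free resolution of a holonomic right module $\mathcal N(\mathcal L)$, and $\mathsf H^i(\mathcal L)$ is the module of global sections of $\mathcal H^i\psi_+\mathcal N(\mathcal L)$.

The wedge product gives a perfect pairing
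$$\bigl(\Omega_W^p(\log B)\otimes\mathcal L\bigr)\otimes\bigl(\Omega_W^{w-p}(\log B)\otimes\mathcal L^{-1}(-B)\bigr)\to\Omega_W^w.$$
The two differentials are adjoint under it, up to sign. Dualizing the resolution therefore gives $\mathbb D\mathcal N(\mathcal L)\cong\mathcal N(\mathcal L^{-1}(-B))$; cf. [EV, App. A].

The direct image of the latter module is the abutment of a spectral sequence with
$$E_1^{p,q}=R^q\psi_*\bigl(\Omega_W^p(\log B)\otimes\mathcal L^{-1}(-B)\bigr)\otimes_{\mathcal O_X}\mathcal D_X,$$
where $E_1^{p,q}$ contributes to degree $p+q-w$. By (2.3), we have $\mathcal H^i\psi_+\mathbb D\mathcal N(\mathcal L)=0$ for $i>0$. Duality commutes with proper direct images and is exact on holonomic modules. This proves (1).

(2) We may replace $X$ by any affine open subset meeting $Z=\psi(W)$. So assume that $Z$ is smooth, and that $\varphi:W\to Z$ and its restrictions to all strata of $B$ are smooth. Let $e=w-\dim Z$, let $\jmath:Z\to X$ be the inclusion, and equip
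$$\mathcal V^l=R^l\varphi_*\bigl(\Omega_{W/Z}^\bullet(\log B)\otimes\mathcal L\bigr)$$
with the Gauss–Manin connection.

Filter the complex computing $\varphi_+\mathcal N(\mathcal L)$ by the degree in $\Omega_Z^\bullet$. The first page of the resulting spectral sequence consists of the Spencer resolutions of the modules $\omega_Z\otimes\mathcal V^l$. Hence
$$\mathcal H^0\psi_+\mathcal N(\mathcal L)=\jmath_+(\omega_Z\otimes\mathcal V^e).$$
Under this identification, $[\eta]$ is the image of $\eta$ under the maps
$$\omega_Z\otimes\varphi_*\bigl(\Omega_{W/Z}^e(\log B)\otimes\mathcal L\bigr)\longrightarrow\omega_Z\otimes\mathcal V^e\longrightarrow\jmath_+(\omega_Z\otimes\mathcal V^e).$$

The second map is injective. Applying (2.2) to the fibres of $\varphi$ gives $R^q\varphi_*(\Omega_{W/Z}^p(\log B)\otimes\mathcal L)=0$ for $p+q=e-1$. So no differential of the Hodge-to-de Rham spectral sequence hits the term in position $(e,0)$, and the first map is injective too. ∎

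## 3. Roots from ample divisors

Put $g=g_1\cdots g_r$. A *log resolution* of $g$ is a projective birational morphism $\mu:Y\to X$ from a smooth variety, which is an isomorphism outside $V(g)$ and for which $D=\mu^{-1}V(g)=\sum_iD_i$ is snc. We write $\nu_i=\nu_{D_i}$. Theorem A will follow from the next result.

**Theorem 3.1.** *Let $\mu:Y\to X$ be a log resolution of $g$, and let $E=D_0$ be balanced. Suppose that there is a $\mu$-ample $\mathbb Q$-divisor $A=\sum_ia_iD_i$ with*
$$a_i\le\nu_i\ \text{ for all }i,\qquad a_0=\nu_0.$$
*Then $b_{\mathfrak a}(-\nu_E/N_E)=0$.*

*Proof.* Put $\alpha=\nu_E/N_E$. The equation (1.1) restricts to open subsets. We may thus shrink $X$, keeping $\mu(E)$ nonempty, so that it has étale coordinates. Set $\omega=\mu^*(\mathrm dx_1\wedge\dots\wedge\mathrm dx_n)$.

*Step 1: the connection.* Let $G$ be the sum of the components of $D$ that are not balanced. For each such $D_i$, the function $\gamma\mapsto\sum_j\gamma_j\operatorname{ord}_{D_i}g_j$ is nonconstant on the hyperplane $\sum_j\gamma_j=-\alpha$ in $\mathbb C^r$. Choose a point $\gamma$ of this hyperplane at which none of these functions takes an integer value.

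Let $z$ be an indeterminate and put $\mathcal L=\mathcal O_Y(-\lceil A\rceil)$. Equip $\mathcal L[z]$ with the connection
$$\nabla=\mathrm d+\sum_j(z+\gamma_j)\frac{\mathrm dg_j}{g_j}.$$
Its residue along $D_i$ is
$$\rho_i(z)=\lceil a_i\rceil+\sum_j(z+\gamma_j)\operatorname{ord}_{D_i}g_j.$$
These polynomials have three properties:

- (a) every $\rho_i(z)$ is nonconstant;
- (b) $\rho_i(0)\notin\mathbb Z$ for each component $D_i$ of $G$;
- (c) $\rho_0(0)=\nu_E-\alpha N_E=0$.

We write $\mathcal L_0$ for $\mathcal L$ with the connection at $z=0$. It is negative, since $A$ is $\mu$-ample. Our object of study is the $\mathcal D_X[z]$-module
$$M=\mathsf H^0\bigl(\mathcal L[z](*G)\bigr).$$

The form $\omega$ generates $\Omega_Y^n(\log D)(-\sum_i\nu_iD_i)$. As $\lceil a_i\rceil\le\nu_i$, with equality for $i=0$, it is a section of $\Omega_Y^n(\log D)\otimes\mathcal L$ that does not vanish identically on $E$.

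If $\sum c_j=1$, then $g^c$ has positive order along every balanced component. So $g^c\omega$ is a section of $\Omega_Y^n(\log D)\otimes\mathcal L(*G)$ that vanishes on $E$. In particular, we have classes $[\omega]$ and $[g^c\omega]$ in $M$.

*Step 2: multiplication by $z$ is injective on $M$.* The short exact sequence given by multiplication by $z$ yields an exact sequence
$$\mathsf H^{-1}(\mathcal L_0(*G))\longrightarrow M\xrightarrow{\ z\ }M.$$
By (b) and Lemma 2.1, the first term equals $\mathsf H^{-1}(\mathcal L_0)$. This vanishes by Proposition 2.3(1).

*Step 3: lifting the functional equation.* By (a) and Lemma 2.1, we may allow arbitrary poles along all of $D$ after tensoring with $\mathbb C(z)$. The cohomology is then computed on the affine variety $U=Y\setminus D=X\setminus V(g)$, where our complex is the Spencer resolution. Therefore
$$M\otimes_{\mathbb C[z]}\mathbb C(z)\cong\bigl(\Gamma(U,\Omega^n_U)\otimes\mathbb C(z)\bigr)\cdot\prod_jg_j^{\,z+\gamma_j},$$
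and $[g^c\omega]$ corresponds to $g^c\omega\prod_jg_j^{z+\gamma_j}$.

Substitute $s_j=z+\gamma_j$ in (1.1) and pass to right modules. We obtain operators $P_c\in\mathcal D_X[z]$, almost all zero, such that
$$u=b_{\mathfrak a}(rz-\alpha)[\omega]-\sum_c[g^c\omega]P_c$$
vanishes in $M\otimes\mathbb C(z)$. So $p(z)u=0$ for some nonzero polynomial $p$. By Step 2 we may assume that $p(0)\ne0$.

*Step 4: taking residues.* By (c), the connection on $\mathcal L_0$ has no pole along $E$. It restricts to a connection on $\mathcal L_E=\mathcal L_0|_E$ with logarithmic poles along $(D-E)|_E$. Its residues are the numbers $\rho_i(0)$. This line bundle is negative for the morphism $E\to X$: since $a_0$ is an integer, we have
$$\mathcal L_E^{-1}-\sum_{i\neq0}(\lceil a_i\rceil-a_i)D_i|_E=A|_E.$$

The Poincaré residue along $E$ commutes with $\nabla$ and with the operators $\mu^*\mathrm dx_k\wedge$. Setting $z=0$ and taking residues thus defines a $\mathcal D_X$-linear map
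$$\operatorname{res}:M\longrightarrow\mathsf H^0\bigl(\mathcal L_E(*G|_E)\bigr)=\mathsf H^0(\mathcal L_E),$$
which kills $zM$. The equality holds by (b) and Lemma 2.1.

By Step 1, we have $\operatorname{res}[g^c\omega]=0$ for all $c$, while $\operatorname{res}[\omega]$ is the class of a nonzero top form on $E$. Proposition 2.3(2) shows that $\operatorname{res}[\omega]\neq0$. Finally,
$$0=\operatorname{res}(p(z)u)=p(0)\,b_{\mathfrak a}(-\alpha)\operatorname{res}[\omega],$$
so $b_{\mathfrak a}(-\alpha)=0$. ∎

### 3.1. Proof of Theorem A

We use a standard form of resolution of singularities; cf. [KW]. A normal variety with a reduced divisor has a log resolution $h$ which is an isomorphism over the snc locus, and which carries an effective $h$-exceptional divisor $C$ with $-C$ being $h$-ample.

Let $h:Y\to X'$ be such a resolution of $(X',D')$. Then $\mu=\pi h$ is a log resolution of $g$. We have
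$$K_{X'}+D'-\pi^*K_X=\sum_{E'\subseteq D'}\nu_{E'}E'=:P,\qquad K_Y+D-\mu^*K_X=\sum_i\nu_iD_i.$$
As $(X',D')$ is log canonical, $h^*P\le\sum_i\nu_iD_i$, with equality along the strict transforms of the components of $D'$.

The divisor $P$ is $\pi$-ample. Hence $A=h^*P-\varepsilon C$ is $\mu$-ample for small rational $\varepsilon>0$. It satisfies the hypotheses of Theorem 3.1 for every balanced component of $D'$. ∎

### 3.2. Proof of Corollary 1.3

Let $X^+$ be the normalized blow-up of $\mathfrak a$. Let $h:Y\to X^+$ be a resolution as above of the pair formed with the preimage of $V(\mathfrak a)$. Write $\mu:Y\to X$ for the composite and $\mathfrak a\mathcal O_Y=\mathcal O_Y(-\Delta)$.

The divisor $-\Delta$ is the pullback of a relatively ample divisor on $X^+$. So $-m\Delta-C$ is $\mu$-ample for some $m\geq1$. Let $P=\sum\nu_{E'}E'$, summed over the components of $\Delta$. For large $k$, the divisor $P-km\Delta-kC$ is $\mu$-ample.

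Take $r=km$, and choose for $g_1,\dots,g_r$ general linear combinations of a fixed set of generators of $\mathfrak a$. For large $k$ they generate $\mathfrak a$. By Bertini's theorem, $\operatorname{div}(\mu^*g_j)=\Delta+G_j$, where $\Delta_{\mathrm{red}}+\sum_jG_j$ is a reduced snc divisor. Thus $\mu$ is a log resolution of $g$, and all components of $\Delta$ are balanced.

The divisor
$$A=P+\sum_jG_j-kC$$
is linearly equivalent to $P-km\Delta-kC$, hence $\mu$-ample. No Rees valuation is a component of $C$, so Theorem 3.1 applies to each of them. ∎

### 3.3. Proof of Theorem B

The motivic zeta function can be computed on an embedded $\mathbb Q$-resolution. By the formula in [LMVV], it then has an expression whose denominators are the terms $1-\mathbb L^{-\nu_E}T^{N_E}$, for the boundary components $E$. So (1) follows from Theorem A.

The corresponding formula for a log resolution of an ideal is standard; see [VZ]. In (2), all divisors occurring in it are Rees valuations, and Corollary 1.3 applies. ∎

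### 3.4. Proof of Corollary 1.4

The case $n=1$ is clear. Otherwise let $\widetilde{\mathbb P}\to\mathbb P^{n-1}$ be a log resolution of $V(g)$, with reduced boundary $B$. Let $\tau:Y\to\widetilde{\mathbb P}$ be the total space of the pullback of $\mathcal O(-1)$, and let $E$ be its zero section.

Then $Y\to\mathbb A^n$ is a log resolution of $g$ with boundary $D=E+\tau^{-1}(B)$, and
$$K_Y+D=\tau^*(K_{\widetilde{\mathbb P}}+B).$$
The log canonical modification is the relative log canonical model
$$X'=\operatorname{Proj}\bigoplus_{m\geq0} H^0(Y,m(K_Y+D));$$
see [OX].

By hypothesis, the sections of some multiple of $K_{\widetilde{\mathbb P}}+B$ define a birational map. Their pullbacks to $Y$ therefore define a map that is birational on $E$. So $E$ is not contracted by $Y\dashrightarrow X'$. It is balanced, with $\nu_E=n$ and $N_E=d$, and Theorem A applies. ∎

## 4. Arrangements

### 4.1. Proof of Theorem C

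We first produce the roots. Let $y$ be dense of codimension $k$, and consider the ideal
$$\mathfrak a_y=\prod_{x\supseteq y}I_x^{m_x}.$$
It involves only $k$ affine coordinates, which form a basis of $y^\perp$.

For each $x\in\mathcal S$ containing $y$, choose a set $\mathcal H_x$ of linear forms spanning $x^\perp$. Take a single form if $x$ is a hyperplane. Otherwise take a circuit, viz. a basis together with the sum of its elements. The products with $m_x$ factors from each $\mathcal H_x$ are forms of degree $N_y$ that generate $\mathfrak a_y$. Their product defines the hyperplane arrangement $\mathcal H=\bigcup_x\mathcal H_x$.

The matroid of $\mathcal H$ is connected. Indeed, each $\mathcal H_x$ lies in a single component, so a splitting of the matroid would contradict the density of $y$.

It follows that the complement of $\mathcal H$ in $\mathbb P^{k-1}$ is of log general type. This is well known, and we recall the argument. Each basis $\beta=\{L_1,\dots,L_k\}\subseteq\mathcal H$ gives a logarithmic top form
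$$\theta_\beta=\mathrm d\log(L_2/L_1)\wedge\dots\wedge\mathrm d\log(L_k/L_1).$$
Any two distinct elements $L,L'$ of a connected matroid lie in a common circuit. So there are bases $\beta,\beta'$ that differ by exchanging $L$ for $L'$, and $\theta_\beta/\theta_{\beta'}$ is a nonzero constant times $L'/L$. Hence the log canonical map is birational.

By Section 3.4, the divisor obtained by blowing up the origin of $\mathbb A^k$ is a balanced component of the log canonical modification. (For $k=1$ it is the origin itself.) This persists after taking the product with $y$. It also persists after restricting to an affine open set that meets $y$ and on which $\mathfrak a=\mathfrak a_y$. Theorem A now gives $b_{\mathfrak a}(-k/N_y)=0$.

It remains to bound the poles. This question is local, so we may assume that all members of $\mathcal S$ contain the origin. The conormal space of any intersection is the direct sum of the maximal dense conormal spaces that it contains. The dense intersections therefore form a building set in the sense of De Concini–Procesi [DP], and this building set contains $\mathcal S$.

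The associated wonderful model is a log resolution of $\mathfrak a$, defined over $K$. It is obtained by successively blowing up the strict transforms of the dense intersections $y$. Its boundary divisors thus have numerical data $\nu=\operatorname{codim}(y)$ and $N=N_y$. All of their candidate poles are roots, by the first part of the proof. ∎

### 4.2. Proof of Theorem D

Write $N=N_y$. Choose a point $v\in y(K)$ lying only on the hyperplanes that contain $y$. For almost all $\mathfrak p$, let $\Phi$ be the indicator function of $v+\mathfrak p\mathfrak o^n$. Then $\mathsf Z_{f,\Phi}(s)$ is $q^{-n-Ns}$ times the integral over $\mathfrak o^n$ for the central subarrangement at $y$.

We may therefore assume that $y$ lies on all hyperplanes of the arrangement $\mathcal A$ defined by $f$, and that $\Phi$ is the indicator function of $\mathfrak o^n$.

Let $\pi_F(Y)$ be the flag Poincaré polynomials of [MV]. For a flag $F=(x_1<\dots<x_\ell)$ in the intersection lattice, $\pi_F$ is the product of the Poincaré polynomials of the $\ell+1$ intervals into which $F$ cuts the lattice. For primes of good reduction, [MV, Thm. B] gives
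$$\mathsf Z_{f,\Phi}(s)=\frac{1-q^{-1}}{1-q^{-k-Ns}}\,R(q,q^{-s}),$$
where
$$R(Q,t)=\sum_F\frac{\pi_F(-Q^{-1})}{1-Q^{-1}}\prod_{x\in F}\frac{Q^{-\operatorname{rk}x}\,t^{N_x}}{1-Q^{-\operatorname{rk}x}\,t^{N_x}}.$$
Here $F$ runs over the flags, possibly empty, in the proper part of the lattice.

Fix a primitive $N$th root of unity $\xi$. Each $x$ in the proper part satisfies $0<N_x<N$, so $\xi^{N_x}\neq1$. Hence $R$ is regular at the point $(u^N,\xi u^k)$ for every real $u>0$.

The polynomial $\pi_F(Y)$ is divisible by $(1+Y)^{|F|+1}$. At $u=1$, only the empty flag survives, and
$$R(1,\xi)=\frac{\pi_{\mathcal A}(Y)}{1+Y}\bigg|_{Y=-1}=(-1)^{k-1}\beta(\mathcal A).$$
Crapo's invariant $\beta(\mathcal A)$ is nonzero because $y$ is dense [Cr].

Thus $u\mapsto R(u^N,\xi u^k)$ is a nonzero rational function, and $R(q,\xi q^{k/N})\ne0$ for all but finitely many $q$. For such $q$, the zeros of $1-q^{-k-Ns}$ with $q^{-s}=\xi q^{k/N}$ are poles of $\mathsf Z_{f,\Phi}$. ∎

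## 5. Examples and applications

### 5.1. Arbitrary forms and ideals

Let $f$ be a form of degree $d$ in $n\geq2$ variables that is divisible by $n+1$ linear forms in general position. The other factors and all multiplicities may be arbitrary. An open subset of a variety of log general type is again of log general type. So $b_f(-n/d)=0$ by Corollary 1.4.

Next, let $\mathfrak a$ be any nonzero proper ideal. Choose an ideal $\mathfrak b$, cosupported in $V(\mathfrak a)$, whose blow-up is a log resolution of $\mathfrak a$. Then $\mathfrak a\mathfrak b$ has the same blow-up, and satisfies the strong monodromy conjecture by Theorem B(2).

### 5.2. Triple diagonals in the braid arrangement

Consider the ideal
$$\mathfrak a=\prod_{1\le i<j<l\le n}(X_i-X_j,\ X_j-X_l).$$
The dense intersections are those on which $k\geq3$ coordinates are equal and the others are free. They have codimension $k-1$ and $N_y=\binom k3$. By Theorem C, the numbers
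$$-\frac{6}{k(k-2)},\qquad 3\le k\le n,$$
are roots of $b_{\mathfrak a}$, and they include the real parts of all poles.

### 5.3. A vanishing residue

Veys observed that $-1/3$ is not a pole of the topological zeta function of
$$f=XY(X-Y)Z^2(X-Z)^4,$$
although the origin is dense with candidate pole $-3/9$; see [BSY]. By Theorem D, for almost all $p$ the Igusa zeta function of $f$ does have poles with real part $-1/3$. They occur wherever $p^{-s-1/3}$ is a primitive ninth root of unity.

### 5.4. Divisors not covered by Theorem A

Let $f$ define a smooth cubic hypersurface in $\mathbb P^4$. The pair $(\mathbb A^5,V(f))$ is log canonical, so it is its own log canonical modification. Yet blowing up the origin produces the pole $-5/3$. This pole is a root of $b_f$, but Theorem A does not detect it. The reason is that the exceptional divisor, with its boundary, is log Fano.

**Question 5.1.** Can Proposition 2.3 be extended to such log Fano divisors, under the assumption that they contribute a pole?
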